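\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\IP{{\mathbb P}}\def\IE{{\mathbb E}}\def\IR{{\mathbb R}}\def\IZ{{\mathbb Z}}
\def\cA{{\mathcal A}}\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}\def\cV{{\mathcal V}}
\def\ov{\overline}\def\wt{\widetilde}\def\ve{\varepsilon}
\def\capa{{\rm cap}}

\begin{document}

\begin{center}
{\bf UNIVERSAL BOUNDS ON THE CRITICAL PARAMETER OF INTERLACEMENT PERCOLATION ON REGULAR GRAPHS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the critical level $u_*$ for the percolation of the vacant set of random interlacements on a regular graph of degree $D$. On $\IZ^d$, Sznitman \cite{SzLow}, \cite{SzUp} proved that $u_*\sim\log d$ as $d\to\infty$. We show that $u_*\ge\log(1/\Delta)-c$ on every regular graph, where $c$ is a universal constant and $\Delta$ is a logarithmically weighted sum of transition probabilities of the walk. We also prove a companion upper bound. It follows that $u_*=\log D+O(1)$, uniformly over all transient arc-transitive graphs, and in particular that $u_*=\log d+O(1)$ on $\IZ^d$. In this class of graphs the error term is optimal.
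\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Random interlacements were introduced in \cite{SzVac} to model the local trace of a random walk which has run for a long time on a large graph. The sites they avoid form the vacant set. On $\IZ^d$, $d\ge3$, this set percolates when the level $u$ lies below a value $u_*\in(0,\infty)$ and does not percolate above it, cf.~\cite{SzVac}, \cite{SiSz}. On the $D$-regular tree, Teixeira \cite{Te} found that
\begin{equation}\label{tree}
u_*=\frac{D(D-1)}{(D-2)^2}\,\log(D-1)=\log D+o(1).
\end{equation}
Guided by this formula, Sznitman showed in Theorem 0.1 of \cite{SzLow} that on $\IZ^d$
\begin{equation}\label{old}
\liminf_d\;u_*/\log d\ge1,
\end{equation}
and he obtained the matching upper bound in \cite{SzUp}. His proof of (\ref{old}) rests on the product structure of the lattice and on the isoperimetry of the hypercube. In the present article we replace the error $o(\log d)$ by a constant, and we do so on general graphs, using only the decay of the transition probabilities of the walk.

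\medskip
Let us describe the set-up. Throughout, $G$ is an infinite, connected, simple graph in which every site has $D\ge3$ neighbors, and on which the simple random walk is transient. The vacant set $\cV^u$ at level $u\ge0$ is constructed in \cite{Te} (we give weight $1/D$ to each edge). It decreases with $u$, and its law is determined by
\begin{equation}\label{law}
\IP[\cV^u\supseteq K]=\exp\{-u\,\capa(K)\},\quad\mbox{for finite $K\subset G$},
\end{equation}
with $\capa(K)$ as in (\ref{cap}). On $\IZ^d$ this is the normalization of \cite{SzLow}. The critical parameter $u_*\in[0,\infty]$ is the infimum of the levels at which $\cV^u$ almost surely has no infinite connected component. We write $p_n(x,y)$ for the transition probabilities of the walk, and set
\begin{equation}\label{Delta}
\ov p_n=\sup_{x,y}p_n(x,y),\qquad \Delta=\sum_{n\ge1}(1+\log n)^2\,\ov p_n\ \in[1/D,\infty].
\end{equation}
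Our main result requires no symmetry of $G$.

\begin{theorem}\label{main}
There is a universal constant $c$ such that, whenever $\Delta<\infty$,
\begin{equation}\label{mainineq}
\log\frac1\Delta-c\ \le\ u_*\ \le\ \big(1+c\sqrt\Delta+c\,\Delta\big)\log D.
\end{equation}
\end{theorem}

Recall that $G$ is vertex-transitive when its automorphisms act transitively on sites, and arc-transitive when they act transitively on ordered pairs of neighbors. For such graphs transience is the only assumption needed.

\begin{theorem}\label{trans}
There is a universal constant $c$ such that every transient arc-transitive graph satisfies
\begin{equation}\label{arc}
\log D-c\ \le\ u_*\ \le\ \log D+c\,\frac{\log D}{\sqrt D},
\end{equation}
and every transient vertex-transitive graph satisfies
\begin{equation}\label{vert}
u_*\ \ge\ \log\frac1\delta-2\log\log D-c,
\end{equation}
where $\delta$ is the probability that the walk returns to its starting point.
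\end{theorem}

Here are some comments. The lattice $\IZ^d$ is arc-transitive, so that (\ref{arc}) sharpens both (\ref{old}) and the main result of \cite{SzUp}. It yields
\[
\frac{1-o(1)}{2d}\le\IP[0\in\cV^{u_*}]\le\frac cd .
\]
Thus the critical density has the order proposed in (4.56) of \cite{SzLow}, although we do not identify the constant in the second inequality. The lower bound in (\ref{arc}) is best possible, up to the value of $c$: in contrast to (\ref{tree}), there are arc-transitive graphs of arbitrarily large degree with $u_*\le\log D-c'$. Moreover (\ref{arc}) fails for general vertex-transitive graphs. The examples are in Remark \ref{final}, where we also explain that Theorem \ref{main} gives $u_*=\log D+O(1)$ on all regular graphs with spectral radius bounded away from $1$.

\medskip
Earlier work beyond lattices and trees has mostly addressed the non-degeneracy of $u_*$, under isoperimetric conditions \cite{Te}, or under regularity assumptions on the volume and the Green function \cite{DPR}. For Bernoulli bond percolation, Hartarsky, Severo and Teixeira \cite{HST} recently derived from weighted isoperimetric inequalities that $p_c\le c/D$ on transitive graphs of superlinear growth. The lower bound in (\ref{arc}) is a statement of the same kind for a site model with long range dependence.

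\medskip
We now sketch the proof of the lower bound. It uses neither renormalization nor sprinkling. We reveal, one site at a time, the open sites connected to the exterior of a large ball. If the center $o$ of the ball is not reached, the walk started at $o$ enters the explored set through a closed site. We show that this cannot happen too often. The main tool is Theorem \ref{avg}: for an arbitrary adapted exploration, the average of a conditionally centered noise under the \emph{final} harmonic measure has a small bias, controlled by $\Delta$. To prove it, we replace the harmonic extension of the noise by a saturated extension, which solves a nonlinear Dirichlet problem and turns out to be a submartingale.

\medskip
In order to apply this tool, we observe that $\cV^u$ contains a Bernoulli percolation in a Gaussian environment, with density of order $e^{-u}$, see Lemma \ref{cox}. This identity is a relative of the isomorphism theorems in \cite{SzIso}, \cite{LJ}. A second submartingale shows in Theorem \ref{env} that the exploration cannot steer the harmonic measure towards atypical parts of the environment. The idea of exploring a cluster and following a conditional mean is familiar for the free field, see \cite{BLM}, \cite{DW}. The upper bound is a union bound based on (\ref{law}), over well spread subsets of a vacant path. Here we follow the principle of R\'ath \cite{Ra}, which builds on the dyadic schemes used for instance in \cite{SzUp}. We measure separation with the Green function instead of the distance.

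\medskip
The article is organized as follows. Section 1 contains notation and elementary estimates. Section 2 is devoted to Theorem \ref{avg}, and Section 3 to the Gaussian environment. The two halves of Theorem \ref{main} are proved in Sections 4 and 5. In Section 6 we deduce Theorem \ref{trans}, and discuss examples and open questions.

\medskip
All constants are positive and universal. In particular they depend neither on $G$ nor on $D$. The symbols $c,c'$ may change value at each occurrence, whereas $c_0,c_1,\dots$ are fixed once they are introduced.

\section{Notation and preliminary estimates}

In this section we fix notation and record what we need about the Green function. Until the end of Section 5 we assume that $\Delta<\infty$.

\medskip
We let $P_x$ and $E_x$ stand for the law and the expectation of the simple random walk $(X_n)_{n\ge0}$ started at $x$, and $Pf(x)=E_x[f(X_1)]$ for its transition operator. For $U\subseteq G$, we denote the entrance, hitting and exit times by $H_U=\inf\{n\ge0;X_n\in U\}$, $\wt H_U=\inf\{n\ge1;X_n\in U\}$ and $T_U=H_{U^c}$. The set $\ov U$ consists of $U$ and its neighbors. The Green function $g(x,y)=\sum_{n\ge0}p_n(x,y)$ is symmetric. For finite $K$ we write $g_K$ for the matrix $(g(x,y))_{x,y\in K}$. The measure $e_K(x)=P_x[\wt H_K=\infty]$, $x\in K$, solves $g_Ke_K=1$, so that
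\begin{equation}\label{cap}
\capa(K)\stackrel{\rm def}{=}\sum_{x\in K}e_K(x)=\langle1,g_K^{-1}1\rangle\ge|K|^2\Big/\sum_{x,y\in K}g(x,y).
\end{equation}
The last step is the Cauchy--Schwarz inequality. The matrix $g_K$ is indeed invertible, and
\begin{equation}\label{half}
g_K\ge\tfrac12 I\quad\mbox{in the sense of quadratic forms}.
\end{equation}
To see this, note that $P$ is a self-adjoint contraction of $\ell^2(G)$, so $\sum_n\alpha^nP^n\ge\frac12I$ for $0<\alpha<1$, and let $\alpha$ tend to $1$.

\begin{lemma}
For $x,y\in G$ and real numbers $N\ge1$, $s>0$, one has
\begin{align}
&g(x,y)\le1_{\{x=y\}}+\Delta,\qquad\sum_{n\ge N}\ov p_n\le\frac{\Delta}{(1+\log N)^2},\label{gb}\\
&\big|\{x\ne y;\ g(x,y)>s\Delta\}\big|\le\frac2{s\Delta}\,\exp\big\{\sqrt{2/s}\big\}.\label{level}
\end{align}
\end{lemma}

\begin{proof}
The bounds (\ref{gb}) are immediate from (\ref{Delta}). Take $N=\exp\{\sqrt{2/s}\}$. By (\ref{gb}), each $x$ in the set of (\ref{level}) satisfies $\sum_{1\le n\le N}p_n(x,y)>s\Delta/2$. The sum of this expression over all $x$ is at most $N$, and (\ref{level}) follows.
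\end{proof}

\section{Averaging along an exploration}

The aim of this section is Theorem \ref{avg}, which only concerns the simple random walk.

\medskip
Fix a site $o$ and a finite set $\Lambda\ni o$. Given a filtration $(\cF_t)_{t=0,1,\dots}$, an \emph{exploration} consists of a stopping time $\tau\le|\Lambda|$ and of distinct sites $y_1,\dots,y_\tau$ of $\Lambda$, such that $y_t$ is $\cF_{t-1}$-measurable on $\{\tau\ge t\}$. We write
\[
K_t=\{y_1,\dots,y_t\},\qquad U_t=\Lambda\setminus K_t,\qquad 0\le t\le\tau .
\]
For random variables $\xi_t$, $t\ge1$, we define the \emph{harmonic average}
\begin{equation}\label{H}
\cH(\xi)=\sum_{1\le t\le\tau}h_t\,\xi_t,\qquad\mbox{where }h_t=P_o\big[X_{T_{U_\tau}}=y_t\big].
\end{equation}
The weights $h_t$ depend on the whole exploration, and hence on the variables $\xi_t$ themselves.

\begin{theorem}\label{avg}
Assume that the $\xi_t$ are bounded and $\cF_t$-measurable, and that $\IE[e^{-\xi_t}\,|\,\cF_{t-1}]\le1$ on $\{\tau\ge t\}$. Then, for a constant $c_0\ge1$,
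\begin{equation}\label{avgineq}
\IE[\cH(\xi)]\ge-c_0\,\Delta.
\end{equation}
\end{theorem}

We begin with the nonlinear Dirichlet problem, which will serve again in Section 3. Define
\[
F(s)=s,\ \mbox{for $s\le0$},\qquad F(s)=\int_0^s\big(1-e^{-1/t^2}\big)\,dt,\ \mbox{for $s>0$}.
\]
This function is smooth and concave, with $0<F'\le1$ and $F(s)\le s\wedge2$. Moreover
\begin{equation}\label{F}
|F''|\le c\,F'\,\big(m^3(1-F')+e^{-m^2/2}\big),\quad\mbox{for every $m\ge1$}.
\end{equation}
Indeed, for $s>0$ one has $|F''(s)|=2s^{-3}(1-F'(s))$. When $s\ge1$, (\ref{F}) follows from $F'(s)\ge s^{-2}/2$. When $s<1$, we have $F'(s)\ge\frac12$, and either $s^{-3}\le m^3$, or $s<1/m$, in which case $2s^{-3}e^{-1/s^2}\le c\,e^{-m^2/2}$.

\medskip
Given a finite set $U$ and a function $\beta:G\to\IR$, we consider the equation
\begin{equation}\label{dir}
w=\beta+F(Pw-\beta)\ \mbox{on $U$},\qquad w=\beta\ \mbox{on $U^c$}.
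\end{equation}
To a solution we attach the functions $b=F'(Pw-\beta)\,1_U$ and $\psi=|F''(Pw-\beta)|\,1_U$, the weights $M_n=\prod_{0\le i<n}b(X_i)$, which vanish for $n>T_U$, and the positive operators
\[
Rf(x)=E_x\Big[\sum_{n\ge0}M_n\,f(X_n)\Big],\qquad Sf=R\big((1-b)f\big).
\]
The operator $R$ is the inverse of $I-bP$. If $k$ is harmonic on $U$, then $(I-bP)k=(1-b)k$. Therefore
\begin{equation}\label{Sk}
Sk=k\ \mbox{when $k$ is harmonic on $U$, and in particular }S1=1.
\end{equation}

\begin{lemma}\label{nl}
Equation {\rm(\ref{dir})} has a unique solution $w=W_U[\beta]$. It has the following properties.

\smallskip\noindent
{\rm i)} $w\le\beta+2$, and $w(x)\le E_x[\beta(X_{T_U})]$ for all $x$.

\smallskip\noindent
{\rm ii)} If $y\in U$, and $\beta'$ agrees with $\beta$ except that $\beta'(y)=w(y)$, then $W_{U\setminus\{y\}}[\beta']=w$.

\smallskip\noindent
{\rm iii)} The restriction of $w$ to $\ov U$ is a smooth function of the restriction of $\beta$ to $\ov U$. If $\beta$ depends smoothly on a real parameter, and dots denote derivatives, then
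\begin{equation}\label{der}
\dot w=S\dot\beta,\qquad\ddot w=S\ddot\beta-R\big(\psi\,(P\dot w-\dot\beta)^2\big).
\end{equation}
In particular $w$ is non-decreasing in $\beta$, and $\max_{\ov U}|w|\le\max_{\ov U}|\beta|$.

\smallskip\noindent
{\rm iv)} Let $f=S\varphi$ with $\varphi\ge0$, and let $\chi\ge0$ vanish outside a set $A$. If $R\chi\le f$ on $A$, then $R\chi\le f$ everywhere. In particular,
\begin{equation}\label{point}
f(x)\,R1_{\{x\}}(o)\le g(x,x)\,f(o),\quad\mbox{for all $x$}.
\end{equation}
\end{lemma}

\begin{proof}
Equation (\ref{dir}) is a fixed point equation for a map $\Psi$ on $\IR^U$ with $|\Psi w-\Psi w'|\le P_U|w-w'|$, where $P_U$ is the restriction of $P$ to $U$. As $P_U^n\to0$, an iterate of $\Psi$ is a contraction. This gives existence and uniqueness, and hence ii). Since $F\le2$ and $F(s)\le s$, we have $w\le\beta+2$ and $w\le Pw$ on $U$, which yields i).

The matrix $I-bP_U$ is invertible, so smoothness follows from the implicit function theorem. Differentiating (\ref{dir}) gives, on all of $G$,
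\[
\dot w=bP\dot w+(1-b)\dot\beta,\qquad\ddot w=bP\ddot w+(1-b)\ddot\beta-\psi\,(P\dot w-\dot\beta)^2 .
\]
This is (\ref{der}). The last claims of iii) follow because $S$ is positive, $S1=1$ and $W_U[0]=0$.

As for iv), we have $f\ge bPf$, so $M_nf(X_n)$ is a non-negative supermartingale. By the strong Markov property,
\[
R\chi(x)=E_x\big[M_{H_A}R\chi(X_{H_A}),H_A<\infty\big]\le E_x\big[M_{H_A}f(X_{H_A}),H_A<\infty\big]\le f(x).
\]
Since $R1_{\{x\}}(x)\le g(x,x)$, the choice $\chi=f(x)\,g(x,x)^{-1}1_{\{x\}}$ gives (\ref{point}).
\end{proof}

The next lemma is the heart of the argument. Although $w$ saturates on $U$, it responds almost linearly to a change of one boundary value, over a range of order $1/\Delta$.

\begin{lemma}\label{conc}
Assume that $\beta=0$ on $U$, and let $y\notin U$. Denote by $J(v)$ the value $W_U[\beta](o)$, viewed as a function of $v=\beta(y)$. Then $J'\ge0$ and
\begin{equation}\label{concineq}
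J''\ge-c_1\Delta\,J'.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{der}), $J'=f(o)$ and $J''=-R(\psi\,(Pf)^2)(o)$, where $f=S1_{\{y\}}$. On $U$ we have $f=b\,Pf$. Further $f(\cdot)\le P_\cdot[H_{\{y\}}<\infty]$, so that
\[
Pf(x)\le P_x[H_{\{y\}}<\infty]\le g(x,y)\le\Delta,\quad\mbox{for $x\in U$}.
\]
Hence $\psi\,(Pf)^2=\sum_{j\ge0}\chi_j$, where
\[
\chi_j=\psi\,(Pf)^2\,1_{A_j},\qquad A_j=\{x\in U;\ 2^{-j-1}\Delta<Pf(x)\le2^{-j}\Delta\}.
\]
Fix $j$ and set $m=4\cdot2^{j/4}$. By (\ref{gb}), and (\ref{level}) with $s=2^{-j-1}$, we have for all $x$
\begin{equation}\label{time}
\sum_{x'\in A_j}g(x,x')\le1+\Delta|A_j|\le1+2^{j+2}\exp\{2^{j/2+1}\}\le e^{m^2/2}.
\end{equation}
From (\ref{F}) and $M_n\,b(X_n)=M_{n+1}$, we obtain
\[
R\chi_j(x)\le c\,4^{-j}\Delta^2\,E_x\Big[\sum_{n\ge0}M_{n+1}\Big(m^3\big(1-b(X_n)\big)+e^{-m^2/2}\,1_{A_j}(X_n)\Big)\Big].
\]
Under $P_x$ we have $M_{n+1}\le M_1=b(x)$, and
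\[
\sum_{n\ge0}M_{n+1}\big(1-b(X_n)\big)\le M_1+\sum_{n\ge1}(M_n-M_{n+1})\le2b(x).
\]
Together with (\ref{time}) this shows that $R\chi_j(x)\le c\,4^{-j}\Delta^2m^3\,b(x)$. For $x\in A_j$ we know that $f(x)\ge2^{-j-1}\Delta\,b(x)$. Consequently $R\chi_j\le c\,2^{-j/4}\Delta\,f$ on $A_j$. By Lemma \ref{nl} iv) this inequality holds at $o$ as well. Summing over $j$ proves (\ref{concineq}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{avg}]
Set $\lambda=c_1\Delta$. In the setting of Lemma \ref{conc}, the function $e^{\lambda v}J'(v)$ is non-decreasing. Integrating on either side of a point $v_0$, we find that
\begin{equation}\label{exp}
J(v)\ge J(v_0)+J'(v_0)\,\lambda^{-1}\big(1-e^{-\lambda(v-v_0)}\big),\quad\mbox{for all $v,v_0\in\IR$}.
\end{equation}
For $t\le\tau$, let $\beta_t$ equal $2+\xi_s/\lambda$ at $y_s$, $s\le t$, and vanish elsewhere. Let $w_t=W_{U_t}[\beta_t]$, so that $w_0=0$.

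On $\{\tau\ge t\}$ we apply (\ref{exp}) with $U=U_t$, $y=y_t$, and $\beta=\beta_{t-1}$ away from $y_t$. The function $J$ and the number $v_0=w_{t-1}(y_t)$ are $\cF_{t-1}$-measurable. By Lemma \ref{nl} i), ii), we have $v_0\le2$ and $J(v_0)=w_{t-1}(o)$. The choice $v=2+\xi_t/\lambda$ thus gives
\[
w_t(o)\ge w_{t-1}(o)+J'(v_0)\,\lambda^{-1}(1-e^{-\xi_t}).
\]
It follows that $w_{t\wedge\tau}(o)$ is a submartingale, and $\IE[w_\tau(o)]\ge0$. On the other hand $w_\tau(o)\le2+\cH(\xi)/\lambda$, by Lemma \ref{nl} i). Hence $\IE[\cH(\xi)]\ge-2c_1\Delta$.
\end{proof}

\section{A Gaussian environment}

In this section we exhibit a subset of $\cV^u$ which is a Bernoulli percolation in a Gaussian environment. We then show in Theorem \ref{env} that the conditional mean of the environment is small at the sites which carry the harmonic measure of an exploration.

\medskip
By (\ref{half}) there is a centered Gaussian field $(z_x)_{x\in G}$ with non-degenerate covariance $g(x,y)-\frac13 1_{\{x=y\}}$. Let $\eta_x$, $x\in G$, be i.i.d.~uniform variables on $[0,1]$, independent of $z$. For $a\ge0$ we define
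\[
\cO^a=\Big\{x\in G;\ \eta_x\le\exp\big\{-\tfrac32(a+z_x)^2\big\}\Big\}.
\]

\begin{lemma}\label{cox}
If $\cV^u$ and $\cO^0$ are independent, then $\cV^u\cap\cO^0$ has the law of $\cO^{\sqrt{2u}}$.
\end{lemma}

\begin{proof}
Let $K$ be finite, and let $\Sigma$ be the covariance matrix of $z$ on $K$, so that $I+3\Sigma=3g_K$. A Gaussian integration and (\ref{cap}) give
\begin{align*}
\IP[\cO^a\supseteq K]&=\det(I+3\Sigma)^{-1/2}\exp\big\{-\tfrac32a^2\langle1,(I+3\Sigma)^{-1}1\rangle\big\}\\
&=\IP[\cO^0\supseteq K]\,\exp\big\{-\tfrac12a^2\,\capa(K)\big\}.
\end{align*}
Such probabilities determine the law of a random set, and the claim follows from (\ref{law}).
\end{proof}

For the rest of this section we assume that $\Delta\le\frac13$, and we consider an exploration for which
\begin{equation}\label{nat}
\cF_t=\sigma\big(y_s,z_{y_s},\eta_{y_s};\ s\le t\wedge\tau\big).
\end{equation}
We write $\mu_t(x)=\IE[z_x\,|\,\cF_t]$, and we let $\zeta_t=\mu_{t-1}(y_t)$ denote the conditional mean of the field at $y_t$ just before it is revealed.

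\begin{theorem}\label{env}
\begin{equation}\label{envineq}
\IE\big[\cH(|\zeta|)\big]\le c\,\Delta^{1/4}.
\end{equation}
\end{theorem}

\begin{proof}
For any deterministic sequence $x_1,\dots,x_t$, the event $\{\tau\ge t,\ y_1=x_1,\dots,y_t=x_t\}$ is determined by the values of $z$ and $\eta$ at $x_1,\dots,x_{t-1}$. Conditional laws given $\cF_t$ can therefore be computed as if $K_t$ were deterministic. In particular, on $\{\tau\ge t\}$,
\begin{equation}\label{incr}
\mu_t=\mu_{t-1}+Z_t\,\gamma_t,\qquad\gamma_t(x)={\rm Cov}(z_x,z_{y_t}\,|\,\cF_{t-1})/\sigma_t,
\end{equation}
where $\sigma_t^2={\rm Var}(z_{y_t}\,|\,\cF_{t-1})$, and $Z_t=(z_{y_t}-\zeta_t)/\sigma_t$ is standard normal given $\cF_{t-1}$.

We first control the kernels $\gamma_t$. For this purpose we introduce
\[
\pi(x,y)=\sum_{n\ge0}\frac{p_n(x,y)}{(n+2)^2},\qquad m(x,y)=\Big(2\log\frac2{\pi(x,y)}\Big)^{1/2}.
\]
The function $\pi$ is positive and symmetric, with $\sum_x\pi(x,y)\le1$ and $\pi(y,y)\ge\frac14$. Thus $m\ge1$ and $m(y,y)\le c$.

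\begin{lemma}\label{ker}
For $1\le t\le\tau$ there is a function $k_t$ on $G$, determined by $y_1,\dots,y_t$, which is harmonic on $K_t^c$ and satisfies
\begin{align}
&|\sigma_t^2-\tfrac23|\le\Delta,\qquad0\le k_t\le1_{\{y_t\}}+\Delta,\qquad|\gamma_t|\le2k_t\ \mbox{on $K_t^c$},\label{k1}\\
&\sum_{t\le\tau,\ y_t\ne x}k_t(x)^2\,m(x,y_t)^3\le c\sqrt\Delta,\quad\mbox{for all $x\in G$}.\label{k2}
\end{align}
\end{lemma}

\begin{proof}
Let $K$ be finite, and let $N_{i,n}$ be the number of times in $[i,n]$ at which the walk lies in $K$. For $\alpha=\pm\frac12$ define
\[
g_K^\alpha(x,y)=\sum_{n\ge0}E_x\big[\alpha^{N_{0,n}},\,X_n=y\big].
\]
The identity $1-\alpha^{N_{0,n}}=\frac{1-\alpha}\alpha\sum_{i\le n}1_K(X_i)\,\alpha^{N_{i,n}}$ and the Markov property give
\[
g(x,y)-g^\alpha_K(x,y)=\frac{1-\alpha}\alpha\sum_{x'\in K}g(x,x')\,g_K^\alpha(x',y).
\]
We first solve this equation for $x\in K$, which is possible by (\ref{half}), and then substitute. We find
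\begin{equation}\label{schur}
g_K^\alpha(x,y)=g(x,y)-\sum_{x',y'\in K}g(x,x')\,\Big(g_K+\frac\alpha{1-\alpha}I\Big)^{-1}(x',y')\,g(y',y).
\end{equation}

For $\alpha=-\frac12$ one has $\frac\alpha{1-\alpha}=-\frac13$. So the covariance of $z$ at $x,y\notin K$, given its values on $K$, equals $g_K^{-1/2}(x,y)-\frac131_{\{x=y\}}$. We set
\[
k_t=g^{1/2}_{K_{t-1}}(\cdot,y_t).
\]
The Markov property shows that $k_t$ is harmonic on $K_t^c$, and that $k_t\le1_{\{y_t\}}+Pk_t$ everywhere. Since $|g_K^{-1/2}|\le g_K^{1/2}\le g$, and $|g_K^{-1/2}(y,y)-1|\le\Delta$ for $y\notin K$, we obtain (\ref{k1}) (note that $\sigma_t^2\ge\frac13$).

For $\alpha=\frac12$ one has $\frac\alpha{1-\alpha}=1$. Thus (\ref{schur}) is the conditional covariance of a Gaussian field with covariance $g$, observed on $K$ with independent standard normal errors. Adding one observation gives
\[
g^{1/2}_{K_{t-1}}(x,x')-g^{1/2}_{K_t}(x,x')=\frac{k_t(x)\,k_t(x')}{1+k_t(y_t)}.
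\]
Summing over $t$, we see that $\sum_tk_t(x)k_t(x')\le3g(x,x')$. Hence, for any integer $N\ge1$,
\begin{equation}\label{k3}
\sum_t\big(P^Nk_t(x)\big)^2\le3\sum_{n\ge2N}\ov p_n,\qquad k_t(x)\le\sum_{n<N}p_n(x,y_t)+P^Nk_t(x),
\end{equation}
where the second bound comes from iterating $k_t\le1_{\{y_t\}}+Pk_t$.

Fix $x$, and let $I=\{t\le\tau;\ y_t\ne x\}$. With $N=1$, (\ref{k3}) gives $\sum_Ik_t(x)^2\le3\Delta$. For $j\ge0$ let $N_j=2^{2^j}$ and $I_j=\{t\in I;\ \pi(x,y_t)\le N_j^{-6}\}$. The $y_t$ are distinct, and $\sum_{n<N}p_n\le(N+1)^2\pi$, so
\[
\sum_{t\in I_j}\Big(\sum_{n<N_j}p_n(x,y_t)\Big)^2\le(N_j+1)^4N_j^{-6}\sum_y\pi(x,y)\le c\,N_j^{-2}.
\]
With (\ref{k3}) and (\ref{gb}) it follows that
\[
\sum_{t\in I_j}k_t(x)^2\le\min\big\{3\Delta,\ cN_j^{-2}+c\,4^{-j}\Delta\big\}\le c\,N_j^{-1}\sqrt\Delta+c\,4^{-j}\Delta\le c\,4^{-j}\sqrt\Delta .
\]
The sets $I_j$ decrease to the empty set. Moreover $m(x,y_t)\le c$ on $I\setminus I_0$, and $m(x,y_t)\le c\,2^{j/2}$ on $I_j\setminus I_{j+1}$. The sum in (\ref{k2}) is therefore at most $c\,\Delta+c\sqrt\Delta\,\sum_j2^{3j/2}\,4^{-j}\le c\sqrt\Delta$.
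\end{proof}

We return to the proof of (\ref{envineq}). Set $\lambda=\Delta^{-1/4}$ and $\phi(s)=(1+\lambda^2s^2)^{1/2}$, so that $\phi(s)\ge\lambda|s|$, $|\phi'|\le\lambda$ and $0\le\phi''\le\lambda^2$. Let $\Phi$ be the convex function equal to $s^2$ on $[0,\Delta]$ and to $2\Delta s-\Delta^2$ on $[\Delta,\infty)$. With a constant $c_2$ to be chosen below, we define
\[
r_t(x)=c_2\,\lambda^2\,\Phi(k_t(x))\,m(x,y_t)^3 .
\]
By (\ref{k1}), $\Phi(k_t)=k_t^2$ away from $y_t$, and $\Phi(k_t(y_t))\le3\Delta$. So (\ref{k2}) yields
\begin{equation}\label{budget}
\sum_{t\le\tau}r_t(x)\le c\,c_2,\quad\mbox{for all $x$}.
\end{equation}
For $t\le\tau$ we let $w_t=W_{U_t}[\beta_t]$, where now
\begin{equation}\label{beta}
\beta_t(x)=\sum_{s\le t}r_s(x)+\begin{cases}-\phi(\mu_t(x)),&\mbox{if $x\in U_t$},\\ 2-\phi(\zeta_i),&\mbox{if $x=y_i$ with $i\le t$},\\-1,&\mbox{if $x\notin\Lambda$}.\end{cases}
\end{equation}
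Then $w_0=-1$, and $w_{t\wedge\tau}(o)$ is integrable by Lemma \ref{nl} iii). We claim that
\begin{equation}\label{sub}
w_{t\wedge\tau}(o)\ \mbox{is a submartingale}.
\end{equation}

We work on $\{\tau\ge t\}$, conditionally on $\cF_{t-1}$, and write $k=k_t$, $m=m(\cdot,y_t)$. For $v\in\IR$ and $\theta\in[0,1]$, let $\beta^{v,\theta}$ be obtained from (\ref{beta}) by replacing $\mu_t$ with $\mu_{t-1}+v\gamma_t$, and $r_t$ with $\theta r_t$. The function $J(v,\theta)=W_{U_t}[\beta^{v,\theta}](o)$ is $\cF_{t-1}$-measurable, and $w_t(o)=J(Z_t,1)$ by (\ref{incr}). The function $\beta^{0,0}$ agrees with $\beta_{t-1}$, except at $y_t$, where it equals $\beta_{t-1}(y_t)+2\ge w_{t-1}(y_t)$. Lemma \ref{nl} ii), iii) thus show that
\begin{equation}\label{start}
J(0,0)\ge w_{t-1}(o).
\end{equation}

Let dots denote derivatives in $v$. Outside $U_t$ we have $\dot\beta=\ddot\beta=0$. So (\ref{k1}) gives $|\dot\beta|\le2\lambda k$ and $\ddot\beta\ge-4\lambda^2\Phi(k)$ everywhere. Since $k$ is harmonic on $U_t$, (\ref{Sk}) and (\ref{der}) imply $|\dot w|\le2\lambda k$, and hence $|P\dot w-\dot\beta|\le4\lambda k$ on $U_t$. Writing $\Gamma=S\Phi(k)$, we deduce from (\ref{der}) that
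\[
\partial_v^2J\ge-4\lambda^2\,\Gamma(o)-16\lambda^2\,R\big(\psi\,\Phi(k)\big)(o).
\]
We apply (\ref{F}) at each $x\in U_t$, with the parameter $m(x)$. This gives
\[
R\big(\psi\,\Phi(k)\big)(o)\le c\,S\big(m^3\Phi(k)\big)(o)+c\sum_{x\in U_t}\pi(x,y_t)\,\Phi(k(x))\,R1_{\{x\}}(o).
\]
By Jensen's inequality and (\ref{Sk}), $\Phi(k)=\Phi(Sk)\le\Gamma$. So (\ref{point}) bounds the last sum by $2\Gamma(o)$. As $m\ge1$, we conclude that
\[
\partial_v^2J\ge-c\,\lambda^2\,S\big(m^3\Phi(k)\big)(o),
\]
with a constant which does not depend on $c_2$. We take $c_2$ equal to this constant. Since $\partial_\theta J=Sr_t(o)$, we then have $\partial_\theta J+\frac12\partial_v^2J\ge0$. The function $J$ is smooth and $\partial_vJ$ is bounded. It\^o's formula for a standard Brownian motion $B$ therefore gives $E[J(B_1,1)]\ge J(0,0)$. Together with (\ref{start}) this proves (\ref{sub}).

Finally, Lemma \ref{nl} i) and (\ref{budget}) show that $w_\tau(o)\le c-\lambda\,\cH(|\zeta|)$. Since $\IE[w_\tau(o)]\ge-1$, the bound (\ref{envineq}) follows.
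\end{proof}

\section{The lower bound}

We now combine Theorems \ref{avg} and \ref{env}. The following statement contains the first inequality of (\ref{mainineq}). It also shows that a vacant site lies in an infinite component with probability bounded away from zero.

\begin{theorem}\label{low}
If $0\le u\le\log(1/\Delta)-c_3$, then for every site $o$,
\begin{equation}\label{theta}
\IP[o\mbox{ belongs to an infinite component of }\cV^u]\ge e^{-u}/700 .
\end{equation}
\end{theorem}

\begin{proof}
Choosing $c_3$ large, we can assume that $\Delta$ is smaller than any given constant. By monotonicity in $u$, it suffices to prove (\ref{theta}) with $400$ in place of $700$, when
\begin{equation}\label{range}
u\ge\tfrac12\quad\mbox{and}\quad e^{-u}\ge400\,c_0\,\Delta.
\end{equation}
Set $a=\sqrt{2u}\ge1$, and call the sites of $\cO^a$ \emph{open}. By Lemma \ref{cox} we may replace $\cV^u$ by $\cO^a$.

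Let $\Lambda$ be a ball with center $o$, with its sites listed in a fixed order. After $t-1$ steps, call a site \emph{active} if it lies outside $\Lambda$, or if it is an open site of $K_{t-1}$. Let $y_t$ be the first site of $U_{t-1}$ with an active neighbor. If there is none, set $\tau=t-1$. This is an exploration for the filtration (\ref{nat}). Write
\[
\omega_t=1\{y_t\mbox{ is open}\},\qquad\chi_t=1\{|\zeta_t|\le1/a\}.
\]
If $o\in K_\tau$, the weights in (\ref{H}) are concentrated on $o$. Otherwise the walk from $o$ leaves $U_\tau$ through a site which is not active, that is, through a closed site of $K_\tau$. In both cases
\begin{equation}\label{conn}
\cH(1)=1\quad\mbox{and}\quad\cH(\omega)\le1_{C_\Lambda},
\end{equation}
where $C_\Lambda$ is the event that an open path joins $o$ to a neighbor of $\Lambda^c$.

Given $\cF_{t-1}$, the variable $z_{y_t}$ is normal with mean $\zeta_t$ and variance $\sigma_t^2$, and $\eta_{y_t}$ is an independent uniform variable. By (\ref{k1}), $3(1-\Delta)\le1+3\sigma_t^2\le4$. Hence on $\{\tau\ge t,\ \chi_t=1\}$,
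\begin{align*}
\IE[\omega_t\,|\,\cF_{t-1}]&=(1+3\sigma_t^2)^{-1/2}\exp\Big\{-\frac{3(a+\zeta_t)^2}{2(1+3\sigma_t^2)}\Big\}\\
&\ge\frac12\exp\Big\{-\frac{u+3/2}{1-\Delta}\Big\}\ge\frac12\,e^{-u-3}\ge q\stackrel{\rm def}{=}\frac{e^{-u}}{50}.
\end{align*}
Here we used $\Delta\le\frac13$ and $u\Delta\le\Delta\log(1/\Delta)\le1/e$. Since $e^{q/2}\big(1-(1-e^{-1})q\big)\le1$, Theorem \ref{avg} applies to $\xi_t=\chi_t(\omega_t-q/2)$, and gives
\[
\IE[\cH(\omega)]\ge\frac q2\,\IE[\cH(\chi)]-c_0\Delta .
\]
By Theorem \ref{env}, $\IE[\cH(1-\chi)]\le c\,a\,\Delta^{1/4}$. As $a^2\le2\log(1/\Delta)$, this is at most $\frac12$ for small $\Delta$. With (\ref{conn}) and (\ref{range}) we arrive at
\[
\IP[C_\Lambda]\ge\frac{e^{-u}}{200}-c_0\Delta\ge\frac{e^{-u}}{400}.
\]
Letting the radius of $\Lambda$ tend to infinity completes the proof.
\end{proof}

\section{The upper bound}

In this section we complete the proof of Theorem \ref{main}. With the examples of Section 6 in mind, we prove slightly more. A self-avoiding path is called \emph{induced} if only consecutive sites of the path are neighbors. Let $\nu\in[1,D]$ be such that
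\begin{equation}\label{nu}
\mbox{for all $n\ge1$, at most $D^2\nu^n$ induced paths with $n$ sites start at any given site.}
\end{equation}
The choice $\nu=D$ is always possible, and turns the next bound into the second inequality of (\ref{mainineq}).

\begin{theorem}\label{up}
\begin{equation}\label{upineq}
u_*\le\log\nu+c\,(\sqrt\Delta+\Delta)\log D.
\end{equation}
\end{theorem}

\begin{proof}
Let $n=\lceil\Delta^{-1/2}\rceil$. Since $\Delta\ge1/D$, we have $n\le D$. For $j\ge0$ and a set $A$ with $n2^j$ sites, we define
\[
\ve_j=n\Delta\,2^{-j/2},\qquad V_j(A)=A\cup\Big\{x;\ \sum_{y\in A}g(x,y)>\ve_j\Big\}.
\]
If $x\in V_j(A)\setminus A$, then $g(x,y)>2^{-3j/2}\Delta$ for some $y\in A$. So (\ref{level}) shows that $V_j(A)$ is finite, and that
\begin{equation}\label{V}
\log\big(D\,|V_j(A)|\big)\le c\,2^{3j/4}\log D.
\end{equation}

We define recursively families $\cA_j(x)$ of sets with $n2^j$ sites. The family $\cA_0(x)$ consists of the ranges of the induced paths with $n$ sites which start at $x$. The family $\cA_{j+1}(x)$ consists of the unions $A\cup A'$, where $A\in\cA_j(x)$, $A'\in\cA_j(x')$ for some neighbor $x'$ of $V_j(A)$, and $A'\cap V_j(A)=\emptyset$.

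Every infinite induced path starting at $x$ contains a member of $\cA_j(x)$, for each $j$. This is clear for $j=0$. If the path contains $A\in\cA_j(x)$, we find $A'$ by applying the induction hypothesis to the part of the path which comes after its last visit to $V_j(A)$.

Let $L_j=\sup_x\log|\cA_j(x)|$. By (\ref{nu}) and (\ref{V}), $L_0\le n\log\nu+2\log D$ and $L_{j+1}\le2L_j+c\,2^{3j/4}\log D$. Therefore
\[
L_j\le2^j\,(n\log\nu+c\log D).
\]
Let $e_j$ be the supremum of $|A|^{-1}\sum_{x,y\in A}g(x,y)$ over all members $A$ of the families of index $j$. Then $e_0\le1+n\Delta$ by (\ref{gb}). The condition $A'\cap V_j(A)=\emptyset$ gives $e_{j+1}\le e_j+\ve_j$. Hence $e_j\le1+5n\Delta$ for all $j$. By (\ref{law}) and (\ref{cap}), the probability that $\cV^u$ contains a member of $\cA_j(x)$ is at most
\[
\exp\Big\{2^j\Big(n\log\nu+c\log D-\frac{u\,n}{1+5n\Delta}\Big)\Big\}.
\]
This tends to zero with $j$ when $u>(1+5n\Delta)(\log\nu+c\,n^{-1}\log D)$. An infinite component of $\cV^u$ contains an infinite geodesic of its own graph distance, and such a path is induced. So for these $u$ there is almost surely no infinite component. Since $n\Delta\le\sqrt\Delta+\Delta$ and $n^{-1}\le\sqrt\Delta$, we obtain (\ref{upineq}).
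\end{proof}

\section{Transitive graphs}

In this last section we estimate $\Delta$ on transient vertex-transitive graphs, and prove Theorem \ref{trans}. We use two known facts.

\medskip
The first concerns the volume $v(r)$ of a ball $B(x,r)$ of radius $r$. Theorem 1.6 of Tessera and Tointon \cite{TT} provides a universal $\ve>0$ such that a vertex-transitive graph with $v(r)\le\ve\,r^3\,v(1)$ for some integer $r\ge1$ is recurrent. In our setting, therefore,
\begin{equation}\label{vol}
v(r)\ge c\,D\,r^3,\quad\mbox{for all integers $r\ge1$}.
\end{equation}
On $\IZ^d$ this is elementary, since $v(r)\ge\binom{d+r}r\ge(d+1)\,r^3/24$.

\medskip
The second is the mass transport principle, see Section 8.2 of \cite{LP}. Let $\Gamma_x$ be the group of automorphisms fixing $x$. There is a positive function $\varpi$ on $G$ with $\varpi(y)/\varpi(x)=|\Gamma_y\,x|/|\Gamma_x\,y|$, and every automorphism invariant function $\varphi\ge0$ on $G\times G$ satisfies
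\begin{equation}\label{mtp}
\sum_y\varphi(x,y)=\sum_y\varphi(y,x)\,\varpi(y)/\varpi(x).
\end{equation}
If $G$ is arc-transitive, then $|\Gamma_x\,y|=D$ for all neighbors $x,y$, so $\varpi$ is constant.

\begin{lemma}\label{heat}
For $n\ge1$, one has $\ov p_n\le c\,D^{-1}n^{-3/2}$ if $G$ is arc-transitive, and $\ov p_n\le c\,D^5n^{-3/2}$ if $G$ is vertex-transitive.
\end{lemma}

\begin{proof}
Assume first that $\varpi$ is constant. Set $\kappa=1$ if $G$ is arc-transitive, and $\kappa=D$ otherwise. We use the averaging argument of Coulhon and Saloff-Coste \cite{CSC} and the method of Nash \cite{Na}, keeping track of the degree.

For each pair $x,y$ at distance at most $r$, pick a geodesic from $x$ to $y$ uniformly at random. Let $\ell(e)$ be the expected number of these geodesics which use the oriented edge $e$. By (\ref{mtp}), the sum of $\ell(e)$ over the $D$ edges leaving a site is at most $r\,v(r)$. In the arc-transitive case $\ell$ is constant. Thus $\ell(e)\le\kappa\,r\,v(r)/D$ in both cases. Let $f_r(x)$ be the average of $f$ over $B(x,r)$, and write $\cE(f)=\langle f,(I-P)f\rangle$. The Cauchy--Schwarz inequality along the geodesics gives
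\begin{equation}\label{poinc}
\|f-f_r\|_2^2\le\frac r{v(r)}\sum_{e=(x,y)}\ell(e)\,\big(f(x)-f(y)\big)^2\le2\kappa\,r^2\,\cE(f).
\end{equation}
Suppose that $\|f\|_1=1$ and $Q=D\|f\|_2^2\le1$. By (\ref{vol}) there is an integer $r\le c\,Q^{-1/3}$ with $\|f_r\|_2^2\le1/v(r)\le\frac14\|f\|_2^2$. Then (\ref{poinc}) yields $D\,\cE(f)\ge c\,\kappa^{-1}Q^{5/3}$.

We apply this to $f=e^{-t(I-P)/2}\,p_1(o,\cdot)$, $t\ge0$. The corresponding function $Q(t)$ satisfies $Q(0)=1$ and $Q'=-D\,\cE(f)\le-c\,\kappa^{-1}Q^{5/3}$. Hence $Q(t)\le c\,(\kappa/t)^{3/2}$. On the other hand $Q(n)=D\,E[p_{N+2}(o,o)]$, where $N$ is a Poisson variable with mean $n$. The probability that $N$ is even and at most $2n-2$ is bounded below for $n\ge1$, and $p_{2k}(o,o)$ is non-increasing in $k$. Therefore
\[
p_{2n}(o,o)\le c\,\kappa^{3/2}D^{-1}n^{-3/2}.
\]
Since $\ov p_1=1/D$ and $\ov p_{2n+1}\le\ov p_{2n}=p_{2n}(o,o)$, the claim follows when $\varpi$ is constant.

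Assume now that $\varpi$ is not constant. By transitivity, $P\sqrt\varpi=\rho\sqrt\varpi$ for some number $\rho$. By (\ref{mtp}), $P\varpi=\varpi$. Consequently
\[
2(1-\rho)=\frac1D\sum_{y\ {\rm neighbor\ of}\ o}\Big(1-\sqrt{\varpi(y)/\varpi(o)}\Big)^2\ge\frac1{4D^3},
\]
because one of the ratios is a quotient of two distinct integers between $1$ and $D$. Now $p_n(x,y)\sqrt{\varpi(y)}\le\rho^n\sqrt{\varpi(x)}$, and $p_n$ is symmetric. Hence $\ov p_n\le\rho^n\le c\,(D^3/n)^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
If $G$ is arc-transitive, Lemma \ref{heat} gives $\Delta\le c/D$, and (\ref{arc}) follows from Theorem \ref{main}.

To prove (\ref{vert}) we may assume that $\delta\le\frac12$, since $u_*\ge0$. We have $\delta\ge p_2(o,o)=1/D$, and
\[
\sum_{n\ge1}\ov p_n\le\frac1D+2\big(g(o,o)-1\big)=\frac1D+\frac{2\delta}{1-\delta}\le5\delta .
\]
Splitting the series (\ref{Delta}) at $n=D^{24}$ and using Lemma \ref{heat}, we find
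\[
\Delta\le c\,\delta\,(\log D)^2+c\,D^5\sum_{n>D^{24}}n^{-5/4}\le c'\,\delta\,(\log D)^2 .
\]
Theorem \ref{main} now yields (\ref{vert}).
\end{proof}

\begin{remark}\label{final}\rm ~

\smallskip\noindent
1) The constant in the lower bound of (\ref{arc}) cannot be replaced by $o(1)$. Replace each site of $\IZ^3$ by $k$ copies, and join two copies when the underlying sites are neighbors. This graph is transient and arc-transitive, with $D=6k$. In an induced path $x_1,x_2,\dots$, the sites $x_i$ and $x_{i+2}$ cannot be copies of the same site when $i\ge2$, for $x_{i-1}$ would then be a neighbor of $x_{i+2}$. So (\ref{nu}) holds with $\nu=5k$, and Theorem \ref{up} gives $u_*\le\log D-\log\frac65+o(1)$ as $k\to\infty$. In view of (\ref{tree}), $u_*-\log D$ has no limit in the class of transient arc-transitive graphs.

\medskip\noindent
2) On any regular graph, $\ov p_n\le\rho^{n-2}/D$ for $n\ge2$, where $\rho$ is the norm of $P$ on $\ell^2(G)$. Hence
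\begin{equation}\label{gap}
\Delta\le\frac c{D(1-\rho)}\,\Big(1+\log\frac1{1-\rho}\Big)^2 .
\end{equation}
By Theorem \ref{main}, $u_*=\log D+O(1)$ on any family of regular graphs with $\rho$ bounded away from $1$.

\medskip\noindent
3) The lower bound in (\ref{arc}) fails for vertex-transitive graphs, even to leading order. Fix an integer $l\ge2$, and consider the Cartesian product of the $k$-regular tree with the complete graph on $k^l$ sites. Here $D=k^l+k-1$ and $D(1-\rho)\ge k-2\sqrt k$, so $\Delta\to0$ as $k\to\infty$, by (\ref{gap}). An induced path never makes two consecutive steps inside a complete graph. Thus (\ref{nu}) holds with $\nu=2k^{(l+1)/2}$ for large $k$, and Theorem \ref{up} gives $u_*\le(\frac12+\frac1{2l}+o(1))\log D$.

\medskip\noindent
4) We have not been able to remove the logarithmic weight from (\ref{Delta}). It is responsible for the term $2\log\log D$ in (\ref{vert}). We do not know whether $u_*\ge\log(1/\delta)-c$ on every regular graph on which all return probabilities are at most $\delta$. The last example also raises the question whether $u_*\ge(\frac12-o(1))\log D$, as $D\to\infty$, for all transient vertex-transitive graphs. \hfill$\square$
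\end{remark}

\end{document}
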